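\documentclass[11pt,twoside]{amsart}

\usepackage{amssymb}
\usepackage[margin=32mm]{geometry}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Cx{\mathbb{C}}
\newcommand\bA{\mathbb{A}}
\newcommand\bG{\mathbb{G}}
\newcommand\bL{\mathbb{L}}
\newcommand\bP{\mathbb{P}}
\newcommand\bF{\mathbb{F}}
\newcommand\one{\mathbf{1}}
\newcommand\ten{\otimes}
\newcommand\by{\times}
\newcommand\co{\colon\thinspace}
\renewcommand\H{\mathrm{H}}
\newcommand\CH{\mathrm{CH}}
\newcommand\CHM{\mathrm{CHM}}
\newcommand\Num{\mathrm{Num}}
\newcommand\DA{\mathrm{DA}}
\newcommand\DM{\mathrm{DM}_{\mathrm{gm}}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\End{\mathrm{End}}
\newcommand\Spec{\mathrm{Spec}\,}
\newcommand\tr{\mathrm{tr}}
\newcommand\sgn{\mathrm{sgn}}
\newcommand\id{\mathrm{id}}
\newcommand\Par{\mathrm{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
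\newcommand\cG{\mathcal{G}}
\newcommand\cN{\mathcal{N}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We show that finite-dimensionality of motives passes from characteristic zero to finite fields. If every complex Chow motive with trivial Betti cohomology vanishes, then every smooth projective variety over a finite field, liftable or not, has a finite-dimensional Chow motive and satisfies the standard conjecture of Lefschetz type. The conservativity conjecture over $\Cx$ therefore yields a conservative fibre functor on geometric motives over every finite field, and implies the Bass--Tate conjecture in positive characteristic.
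\end{abstract}

\title[Faithful fibre functors for motives]{Faithful fibre functors for motives: reduction modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Pridham's Tannaka duality (\cite[Theorem 2.9]{Pri}) attaches a dg coalgebra $C$ to a dg category $\cA$ with a fibre functor $\omega$, and identifies the derived category of $C$-comodules with the quotient $\cD(\cA)/\ker\omega$. A motivic Galois group thus sees everything except the motives with no cohomology, and the basic question is whether there are any. For geometric motives over $\Cx$, the conservativity conjecture (\cite{Ayo3}) says that there are not. A weak form of it is the statement
\begin{equation}\label{faithful}
 \text{\emph{a Chow motive over $\Cx$ with trivial Betti cohomology is zero.}}\tag{$*$}
\end{equation}
This also follows from the Kimura--O'Sullivan conjecture (\cite{Kim,AK}) that Chow motives over $\Cx$ are finite-dimensional. It contains Bloch's conjecture for surfaces with $p_g=0$, a proof of which has been announced in \cite{OAI}.

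Our aim is to show that \eqref{faithful} already controls motives over finite fields. Theorem \ref{mainthm} deduces from it that, for every smooth projective variety $X$ of dimension $n$ over a finite field,
\begin{enumerate}
 \item the Chow motive $h(X)$ is finite-dimensional, with a canonical Chow--K\"unneth decomposition $\bigoplus_w h^w(X)$, and
 \item the Lefschetz maps $h^w(X)\ten \bL^{n-w}\to h^{2n-w}(X)$ are isomorphisms of Chow motives.
\end{enumerate}
The second statement contains Grothendieck's standard conjecture of Lefschetz type. The theorem respects dimensions: to obtain (1) and (2) for $X$, it is enough that complex varieties of dimension at most $n$ have finite-dimensional motives.

For varieties which lift to characteristic zero, finite-dimensionality passes to the special fibre by specialisation of cycles. Most varieties do not lift, and the implications across characteristics that we know of concern abelian varieties, notably Milne's deduction of the Tate and Hodge standard conjectures for these from the Hodge conjecture (\cite{Mil1,Mil2}). The closest precedents for our method are two ideas of Ayoub. In \cite{Ayo1}, he transports finiteness properties of motives along degenerations by means of nearby cycles, the outcome for general motives being the weaker property of Schur-finiteness. In \cite{Ayo4}, he builds Weil cohomology theories in characteristic $p$ from one in characteristic zero, through rigid analytic lifts. For recent consequences of Schur-finiteness, see \cite{Hys}.

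Our first observation is that a smooth affine variety $U$ in characteristic $p$ has a lift carrying a cyclic cover which is split on the special fibre, but totally ramified at infinity on the generic fibre. As for the generic Kummer sheaves of \cite{GL}, the non-trivial part of such a cover has pure cohomology in a single degree, so \eqref{faithful} makes its motive finite-dimensional. Specialising, we find that the cycle which expresses finite-dimensionality vanishes on the powers of $U$ (Proposition \ref{affineprop}).

This relation says nothing about cycles supported at infinity, and the second observation recovers these. We realise two copies of a blow-up of $X$, glued along a hyperplane section $Y$, as a limit of double covers. The anti-invariant part of the limit is a mixed motive $E$, built from the motives of $X$, $Y$ and a smaller linear section, and it is finite-dimensional (Theorem \ref{limitthm}). Frobenius therefore satisfies its characteristic polynomial on $E$. Following Katz and Messing (\cite{KM}), we then use Deligne's gcd theorem to choose $Y$ so that a given eigenvalue is not a root of this polynomial. The corresponding summand of $E$ vanishes, and this vanishing supplies the algebraic cycles needed for (1) and (2).

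Section \ref{liftsn} contains the lifting argument, and Section \ref{nearbysn} constructs $E$. The main theorem is proved in Section \ref{frobsn}, where we also obtain a conservative fibre functor on geometric motives over a finite field (Corollary \ref{fibrecor}) and the Bass--Tate conjecture in characteristic $p$ (Corollary \ref{BTcor}).

The result is an implication between conjectures, and we do not prove \eqref{faithful}. Nor do we obtain the Hodge standard conjecture, or the agreement of numerical and $\ell$-adic homological equivalence, and our use of Frobenius confines the main theorem to algebraic extensions of $\bF_p$. The Tate and Beilinson conjectures together would also imply (1) and (2), and a proof of these is announced in \cite{Sun}. We have not been able to verify that argument, whose Proposition 3.12 appears to identify a functor with its $\ell$-completion, and we make no use of it.

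\subsection*{Notational conventions}

Chow groups and motives have rational coefficients. Smooth projective varieties are equidimensional, but need not be connected. We write $\CHM(K)$ for the category of Chow motives over a field $K$, with $h$ contravariant and $h(\bP^1)=\one\oplus\bL$.

We write $\DA(T)$ for the category of \'etale motives over a scheme $T$, and $\DM(K)$ for the constructible objects of $\DA(\Spec K)$, referring to \cite{Ayo2,CD} for the six operations. For $\pi\co T\to \Spec K$, we put $h(T,\cF):=\pi_*\cF$, $h(T):=\pi_*\one$ and $h_c(T):=\pi_!\one$, so that $\bL=\one(-1)[-2]$. When $K$ is perfect, $\DM(K)$ is Voevodsky's category. It contains $\CHM(K)$ as a full tensor subcategory, and $\Hom(M,N[i])=0$ for Chow motives $M,N$ and $i>0$ (\cite{Voe,Bon}). Extension of scalars to $\bar K$ is injective on Chow groups and faithful on $\DM(K)$.

The symbol $\H^*$ denotes Betti realisation over $\Cx$, and geometric $\ell$-adic realisation over a finite field.

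\tableofcontents

\section{Lifting finite-dimensionality}\label{liftsn}

\subsection{Parity}

\begin{definition}
For $n\in\Z$ and $m\ge 1$, set
\[
 a_{m,n}:=\sum_{\sigma\in S_m}\sgn(\sigma)^{n+1}\sigma\in \Q[S_m].
\]
Say that a motive $M$ has parity $n$ if $a_{m,n}$ acts as zero on $M^{\ten m}$ for some $m$. Thus $M$ has parity $0$ if an exterior power vanishes, and parity $1$ if a symmetric power vanishes. A motive is finite-dimensional if it is the direct sum of motives of these two kinds.
\end{definition}

Parity is preserved by direct summands, finite sums, duals, tensor functors and $-\ten\bL$, and is reversed by the shift. The following facts are standard.

\begin{lemma}\label{paritylemma}
Let $k$ be $\Cx$ or a finite field, and let $M\in\DM(k)$ have parity $n$.
\begin{enumerate}
 \item Take $f\in\End(M)$, and write
 \[
  \sum_i(-1)^i\tr(f^j|\H^iM)=\sum_{\alpha}m_{\alpha}\alpha^j\qquad (j\ge 1),
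 \]
 with the $\alpha$ distinct and non-zero and $m_{\alpha}\neq 0$. Then $f$ is annihilated by a non-zero polynomial over $\Q$ whose non-zero roots are among the $\alpha$.
 \item If $\H^*M=0$, then $M=0$. An endomorphism of $M$ which is invertible on $\H^*M$ is invertible.
 \item If $M\to M'\to M''$ is an exact triangle and $M''$ has parity $n$, then so does $M'$.
 \item If $M$ is a Chow motive, then its numerically trivial endomorphisms are nilpotent.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), a shift reduces us to the case $\Lambda^mM=0$. Taking the trace of $a_{m,0}\circ(f^{\ten (m-1)}\ten\id)$ over the first $m-1$ factors gives the Cayley--Hamilton identity
\[
 \sum_{i=0}^{m-1}(-1)^i\tr(\Lambda^if)f^{m-1-i}=0
\]
of \cite[\S 7.2]{AK}. The traces lie in $\End(\one)=\Q$ and can be computed on cohomology, so
\[
 \sum_{i=0}^{m-1}(-1)^i\tr(\Lambda^if)T^i=\exp\Big(-\sum_{j\ge 1}\tr(f^j)\frac{T^j}{j}\Big)=\prod_{\alpha}(1-\alpha T)^{m_{\alpha}},
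\]
which identifies the roots.

If $\H^*M=0$, then (1) makes $\id_M$ nilpotent. For any $f$, it also gives a decomposition $M=M_0\oplus M_1$ with $f$ nilpotent on $M_0$ and invertible on $M_1$. If $\H^*f$ is invertible, then $\H^*M_0=0$, and this proves (2).

Statement (3) is the main theorem of \cite{Gul}, and (4) is \cite[Proposition 7.5]{Kim}.
\end{proof}

We now isolate the hypothesis that we use in characteristic zero.

\begin{definition}
Let $\Par(n)$ be the following statement: if $T$ is a smooth projective complex variety of dimension $n$, and $M$ is a direct summand of $h(T)$ with $\H^iM=0$ for all $i\ne n$, then $M$ has parity $n$.
\end{definition}

\begin{lemma}\label{hyplemma}
The statement $\Par(n)$ follows from \eqref{faithful}. It also follows from finite-dimensionality of the motives of smooth projective complex varieties of dimension $n$.
\end{lemma}
\begin{proof}
The image of $a_{m,n}$ on $M^{\ten m}$ is a Chow motive whose cohomology is the $m$th exterior power of the vector space $\H^nM$. This is zero for large $m$, giving the first statement.

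In the second case, $M$ is finite-dimensional by \cite[Proposition 6.9]{Kim}. A motive of parity $n+1$ has no cohomology in degree $n$, so the summand of $M$ of that parity vanishes by Lemma \ref{paritylemma}(2).
\end{proof}

\subsection{Affine varieties}

For the rest of this section, $K$ is a countable algebraically closed field of characteristic $p>0$.

\begin{definition}
Given a smooth variety $U$ of dimension $n$, write $\Gamma_{\sigma}\subset U^m\by U^m$ for the graph of the permutation $\sigma\in S_m$, and set
\[
 \kappa_m(U):=\sum_{\sigma\in S_m}\sgn(\sigma)^{n+1}[\Gamma_{\sigma}]\in \CH^{mn}(U^{2m}).
\]
\end{definition}

When $U$ is projective, this is the correspondence by which $a_{m,n}$ acts on $h(U)^{\ten m}$.

\begin{proposition}\label{affineprop}
Assume $\Par(n)$, with $n\ge 1$. If $U$ is a smooth connected affine $K$-variety of dimension $n$, then $\kappa_m(U)=0$ for some $m$.
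\end{proposition}
\begin{proof}
Let $O$ be the ring of Witt vectors of $K$. Since $K$ is countable, we may identify an algebraic closure of $O[1/p]$ with $\Cx$. By \cite[Th\'eor\`eme 6]{Elk}, $U$ is the special fibre of a smooth affine $O$-scheme $\cU$, which we may take to be connected. Choose generators $x_1,\ldots,x_r$ for its coordinate ring over $O$, and put
\[
 \phi_i:=1+px_i.
\]
Inverting the $\phi_i$ does not affect the special fibre, so we assume that they are units on $\cU$. Then $(\phi_1,\ldots,\phi_r)$ is a closed immersion of $\cU_{\Cx}$ in $\bG_m^r$. The variety $\cU_{\Cx}$ is connected, because $\cU$ is connected and has an $O$-point by Hensel's lemma.

Choose a smooth projective compactification $\bar U$ of $\cU_{\Cx}$ whose boundary $D=\bigcup_j D_j$ is a divisor with simple normal crossings. For each $j$, some $\phi_i$ has non-zero order along $D_j$. Otherwise the spectrum of the local ring of $D_j$ would map to $\bG_m^r$, and hence to its closed subscheme $\cU_{\Cx}$, contradicting separatedness of $\bar U$. A suitable monomial $\phi$ in the $\phi_i$ therefore has non-zero order along every $D_j$. Take a prime $N\neq p$ dividing none of these orders, and let $\cV\to\cU$ be the \'etale $\mu_N$-torsor
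\[
 y^N=\phi.
\]
As $\phi\equiv 1 \bmod p$, the special fibre of $\cV$ is $U\by\mu_N$. Write $V:=\cV_{\Cx}$, and let $\bar V$ be the normalisation of $\bar U$ in $V$.

The fibres of $\bar V\to\bar U$ are the $\mu_N$-orbits. The fixed locus has closed image, and this image contains the generic point of each $D_j$ by our choice of $N$. Thus $\mu_N$ fixes $\bar V\setminus V$ pointwise. For the idempotent $e:=1-\frac1N\sum_{\zeta\in\mu_N}[\zeta]$, it follows that
\begin{equation}\label{cleaneq}
 e\H^i(\bar V)=e\H^i_c(V),
\end{equation}
and this is zero for $i<n$ because $V$ is smooth and affine.

We next replace $\bar V$ with a smooth variety. Kawamata's covering lemma (\cite[Theorem 1-1-1]{KMM}) gives a finite Galois cover $T_0\to\bar U$, with group $G$ say, such that $T_0$ is smooth and projective and the pullback of each $D_j$ is divisible by $N$. On $T_0$, the function $\phi$ is locally a unit times an $N$th power, so the pullback of $V$ extends to an \'etale $\mu_N$-torsor $T\to T_0$. The variety $T$ is smooth and projective of dimension $n$, it has an action of $G\by\mu_N$, and $T/G=\bar V$.

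Let $M$ be the image of the idempotent $e\cdot\frac1{|G|}\sum_{g\in G}[g]$ on $h(T)$. Then $\H^*M=e\H^*(\bar V)$ vanishes in degrees below $n$, by \eqref{cleaneq}. The idempotent is its own transpose, so Poincar\'e duality gives vanishing in degrees above $n$ as well. By $\Par(n)$, there is an $m$ for which $a_{m,n}$ annihilates $M^{\ten m}$.

This is a relation in the Chow group of $T^{2m}$. We restrict it to the preimage of $V^{2m}$, and push forward along the finite map to $V^{2m}$. Write $e^{\ten m}=\sum_{\zeta\in\mu_N^m}c_{\zeta}[\zeta]$, and let $\Gamma_{\zeta,\sigma}\subset\cV^m\by_O\cV^m$ be the graph of $\zeta\circ\sigma$. For each $g \in G^m$, the graph of $g\circ\zeta\circ\sigma$ maps onto $(\Gamma_{\zeta,\sigma})_{\Cx}$ with the same degree $|G|^m$, so the relation becomes
\[
 \sum_{\sigma,\zeta}\sgn(\sigma)^{n+1}c_{\zeta}[\Gamma_{\zeta,\sigma}]=0
\]
in the Chow group of $V^{2m}$. It then holds over $O[1/p]$ as well.

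The specialisation homomorphism of \cite[\S 20.3]{Ful} does not require properness, and the graphs are flat over $O$. The same relation therefore holds on the special fibre $(U\by\mu_N)^{2m}$. On restricting to the component $(U\by\{1\})^{2m}$, only the terms with $\zeta=1$ survive, and we obtain
\[
 \big(1-\tfrac1N\big)^m\kappa_m(U)=0.\qedhere
\]
\end{proof}

\subsection{Anti-invariant motives}

Given an involution $\iota$ of an object $M$, write $M^-$ for the image of the idempotent $(1-\iota)/2$.

\begin{corollary}\label{anticor}
Assume $\Par(n)$, with $n \ge 1$. Let $W$ be a smooth connected projective $K$-variety of dimension $n$ with an involution $\iota$. Suppose that $D_1,\ldots,D_s$ are smooth $\iota$-stable divisors, that $\iota$ acts trivially on each motive $h(D_i)$, and that $U:=W\setminus\bigcup_iD_i$ is affine. Then $h(W)^-$ has parity $n$.
\end{corollary}
\begin{proof}
Take $m$ with $\kappa_m(U)=0$. By the localisation sequence, $\kappa_m(W)$ is a sum of classes pushed forward from the subvarieties
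\[
 W^{b-1}\by D_i\by W^{2m-b}\subset W^{2m},\qquad 1\le b\le 2m.
\]
Let $e_b$ be the operator $(1-\iota)/2$, applied in the $b$th coordinate. It annihilates the Chow group of the subvariety displayed, since $h(D_i)^-=0$. The $e_b$ commute, so $e_1\cdots e_{2m}\kappa_m(W)=0$. This class is the endomorphism $a_{m,n}$ of $(h(W)^-)^{\ten m}$.
\end{proof}

\section{Nearby cycles}\label{nearbysn}

From now on, $k$ is a finite field with $q$ elements. In this section, $S$ is the spectrum of the henselisation of $\bar k[t]$ at $t=0$. Its generic point is $\eta$ and its closed point is $s=\Spec\bar k$. We write $j$ and $i$ for the inclusions of the generic and special fibres of any $S$-scheme.

\subsection{Background terminology}

We will use the motivic nearby cycle functor of \cite[\S 10]{Ayo2}. For each quasi-projective $S$-scheme $T$, this is an exact functor $\Psi_T\co\DA(T_{\eta})\to\DA(T_s)$ with a natural transformation $i^*\to\Psi_Tj^*$. It has the following properties.
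\begin{enumerate}
 \item[(a)] For each $S$-morphism $g$, there are transformations $g^*\Psi\to\Psi g^*$ and $\Psi g_*\to g_*\Psi$, compatible with $i^*\to\Psi j^*$. The first is invertible when $g$ is smooth, and the second when $g$ is projective.
 \item[(b)] The map $\one\to\Psi_S\one$ is invertible.
 \item[(c)] The functor $\Psi_S$ restricts to a symmetric monoidal functor $\DM(\eta)\to\DM(\bar k)$.
\end{enumerate}
By (a) and (b), the map $\one\to\Psi_T\one$ is invertible wherever $T$ is smooth over $S$. We abbreviate $\Psi_Tj^*$ to $\Psi$.

\subsection{The degenerating conic}

Let $\cC\subset\bP^2_S$ be the conic $uv=tw^2$, with the involution $\iota$ exchanging $u$ and $v$. The formula $x=(u+v)/w$ defines a finite flat $\iota$-invariant morphism
\[
 g\co\cC\to\bP^1_S
\]
of degree two. In every characteristic, the generic fibre $\cC_{\eta}$ is isomorphic to $\bP^1$. The special fibre consists of two lines, which are exchanged by $\iota$ and meet over $x=0$, and each of them maps isomorphically to $\bP^1$. In particular, the branch locus of $g$ meets the special fibre only at $0$.

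Put $\cN:=(g_*\one)^-\in\DA(\bP^1_S)$. Write $z\co\{0\}\to\bP^1$ and $\nu\co\bP^1\setminus\{0\}\to\bP^1$ for the inclusions, over $k$ or $\bar k$.

\begin{lemma}\label{coniclemma}
There is an exact triangle
\[
 z_*\bL\to \nu_!\one\to\cG
\]
in $\DA(\bP^1_k)$ with $\cG_{\bar k}\cong\Psi\cN$.
\end{lemma}
\begin{proof}
The description of the special fibre gives $i^*\cN\cong \nu_!\one$. Since $\cC$ is smooth over $S$ away from the node, the map $i^*\cN\to\Psi\cN$ is invertible away from $0$, so its cone has the form $z_*\Phi$. Applying $h(\bP^1,-)$ and using (a), we obtain an exact triangle
\[
 h_c(\bA^1)\to\Psi_S(h(\cC_{\eta})^-)\to\Phi.
\]
The first term is $\bL$. The second is zero, because automorphisms of $\bP^1$ act trivially on its motive. Thus $\Phi\cong\bL[1]$, and $\Psi\cN$ is the cone of a morphism $z_*\bL\to \nu_!\one$ over $\bar k$.

It remains to see that this morphism is defined over $k$. Over either $k'=k$ or $k'=\bar k$, we have an exact triangle $z^!\nu_!\one\to\bL\to\one$, giving an exact sequence
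\[
 \Hom(\bL,\one[-1])\to\Hom(z_*\bL,\nu_!\one)\to\End(\bL)\to\Hom(\bL,\one).
\]
The first group is $(k')^{\by}\ten\Q=0$, and the last is $\CH^1(\Spec k')=0$. Hence $\Hom(z_*\bL,\nu_!\one)=\Q$ over both fields.
\end{proof}

The object $\cG$ is a motivic version of Beilinson's maximal extension (\cite{Bei}) of the constant sheaf across $0$.

\subsection{The limit motive}

Let $X$ be a smooth projective geometrically connected $k$-variety of dimension $n\ge 2$. Take a pencil of hyperplane sections, for some projective embedding, whose base locus $Z$ is smooth of codimension two. Let $\tilde X$ be the blow-up of $X$ along $Z$, and $f\co\tilde X\to\bP^1$ the resulting morphism. We assume that the member $Y=f^{-1}(0)$ of the pencil is smooth.

\begin{theorem}\label{limitthm}
If $\Par(n)$ holds, then there is a motive $E\in\DM(k)$ of parity $n$, with exact triangles
\begin{align}
 h(Y)\ten\bL\to h_c(\tilde X\setminus Y)&\to E,\label{tri1}\\
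 h_c(\tilde X\setminus Y)\to h(\tilde X)&\to h(Y).\label{tri2}
\end{align}
\end{theorem}
\begin{proof}
Set $E:=h(\tilde X,f^*\cG)$. Lemma \ref{coniclemma} and base change give \eqref{tri1}, while \eqref{tri2} is the localisation triangle. It suffices to show that $E_{\bar k}$ has parity $n$.

Form the double cover
\[
 \cW:=\tilde X_S\by_{\bP^1_S}\cC
\]
of $\tilde X_S$, with the involution induced by $\iota$. In $\bP^1_S$, the branch locus of $g$ and the set of critical values of $f$ are closed subsets which do not meet in the special fibre, so they are disjoint. At each point of $\cW$, one of the projections to $\tilde X_S$ and to $\cC$ is therefore smooth. It follows that $\cW_{\eta}$ is smooth, and that $\cW$ is smooth over $S$ at the points of the special fibre not lying over $Y$. Proper base change for $g$ gives
\[
 h(\tilde X_{\eta},f^*\cN)\cong h(\cW_{\eta})^-.
\]

We claim that this motive has parity $n$. This can be checked over an algebraic closure $K$ of the fraction field of $S$, which is countable. The variety $W:=\cW_K$ is connected, since the fibres of $W\to\cC_K$ are hyperplane sections of $X_K$. The point $c=(\sqrt t:\sqrt t:1)$ of $\cC_K$ is fixed by $\iota$, and is the only point over the branch point $g(c)$. Let $D_1\subset W$ be the fibre over $c$, and let $D_2=Z\by\cC_K$ be the preimage of the exceptional divisor $Z\by\bP^1$ of $\tilde X$. Both divisors are smooth. The involution is the identity on $D_1$, and it acts trivially on $h(D_2)=h(Z)\ten h(\cC_K)$. Finally, $W\setminus(D_1\cup D_2)$ is finite over the complement in $X_K$ of the hyperplane section with parameter $g(c)$, so it is affine. The claim now follows from Corollary \ref{anticor}.

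Next consider the transformation $f^*\Psi\cN\to\Psi f^*\cN$. By (a), it is invertible on the open set where $f$ is smooth, and this set contains $Y$. It is also invertible away from $Y$, because there the compatible maps from $f^*i^*\cN$ to both sides are invertible, by smoothness of $\cC$ and $\cW$ over $S$. It is thus an isomorphism, and a second application of (a) gives
\[
 E_{\bar k}\cong h(\tilde X_{\bar k},\Psi f^*\cN)\cong\Psi_S(h(\cW_{\eta})^-).
\]
This has parity $n$ by (c).
\end{proof}

\begin{remark}
It is essential that $h(\cW_{\eta})^-$ has parity $n$ modulo rational equivalence. The corresponding statement modulo homological equivalence is elementary, but it does not survive the functor $\Psi_S$, since we do not know that a geometric motive over $\bar k$ with trivial cohomology is zero. The same issue arises for the non-proper specialisation in Proposition \ref{affineprop}.
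\end{remark}

\section{Frobenius}\label{frobsn}

\subsection{Primary decomposition}

The $q$-power Frobenius morphisms commute with finite correspondences. They therefore induce an automorphism $F$ of the identity functor on $\DM(k)$, compatible with shifts and tensor products. We normalise $F$ to act on $h(X)$ by pullback, so it acts on $\bL$ as multiplication by $q$. Its use to decompose motives goes back to Soul\'e (\cite{Sou}); see also \cite{Kah}.

A Weil number of weight $w\in\Z$ is an algebraic number all of whose conjugates have absolute value $q^{w/2}$.

\begin{definition}
Say that $M\in\DM(k)$ is of Weil type if $F_M$ is annihilated by a non-zero polynomial over $\Q$ whose roots are Weil numbers. We then have a primary decomposition
\[
 M=\bigoplus_{\pi}M_{\pi},
\]
indexed by the monic irreducible polynomials $\pi\in\Q[T]$, with $\pi(F)$ nilpotent on $M_{\pi}$. Write $M_{(w)}$ for the sum of those $M_{\pi}$ for which the roots of $\pi$ have weight $w$.
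\end{definition}

If two polynomials annihilate $F$ on two terms of an exact triangle, then their product annihilates $F$ on the third. Motives of Weil type thus form a thick subcategory. On this subcategory, $M\mapsto M_{\pi}$ is an exact functor.

For $M=M_{(w)}$, write $M^*:=M^{\vee}\ten\bL^{w}$, which again has weight $w$. If $\alpha$ has weight $w$, then $q^w/\alpha$ is its complex conjugate, so $(M_{\pi})^*=(M^*)_{\pi}$.

\begin{definition}
Say that a smooth projective $k$-variety $X$ of dimension $n$ is standard if
\begin{enumerate}
 \item $h(X)$ is of Weil type, and each $h^w(X):=h(X)_{(w)}$ has parity $w$;
 \item for every ample class $L$ and every $w\le n$, the morphism
 \[
  L^{n-w}\co h^w(X)\ten\bL^{n-w}\to h^{2n-w}(X)
 \]
 is an isomorphism.
\end{enumerate}
\end{definition}

By the Riemann hypothesis (\cite{Del1}), the cohomology of $h^w(X)$ is $\H^w(X)$. The motive of a standard variety is thus finite-dimensional, and the $h^w(X)$ form a Chow--K\"unneth decomposition. Poincar\'e duality gives
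\begin{equation}\label{dualeq}
 h^{2n-w}(X)\cong h^w(X)^{\vee}\ten\bL^n,
\end{equation}
so $h^w(X)^*\cong h^w(X)$ for all $w$ when $X$ is standard.

Write $k_r$ for the extension of $k$ of degree $r$.

\begin{lemma}\label{descentlemma}
If $X_{k_r}$ is standard, then so is $X$.
\end{lemma}
\begin{proof}
Base change is faithful and takes $F^r$ to the Frobenius of $k_r$. Hence $h(X)$ is of Weil type, $h^w(X)_{k_r}=h^w(X_{k_r})$, and $h^w(X)$ has parity $w$. The inverse of $L^{n-w}$ over $k_r$ is Galois-invariant, so is defined over $k$.
\end{proof}

\subsection{The main theorem}

We need one further input from $\ell$-adic cohomology. For a smooth member $Y$ of a pencil on $X$, write
\[
 V(Y):=\H^{n-1}(Y)/\H^{n-1}(X).
\]
The characteristic polynomial of Frobenius on $V(Y)$ has rational coefficients.

\begin{lemma}[Deligne]\label{gcdlemma}
Let $X$ be a smooth projective geometrically connected $k$-variety of dimension $n\ge 2$, and take a sufficiently general Lefschetz pencil of hypersurface sections of degree at least two, defined over $k$. For each non-zero algebraic number $\alpha$, there exist $r\ge 1$ and a smooth member $Y$ of the pencil over $k_r$ such that $\alpha^r$ is not an eigenvalue of the Frobenius of $k_r$ on $V(Y)$.
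\end{lemma}
\begin{proof}
The gcd theorem (\cite[Th\'eor\`eme 4.5.1]{Del1}, also stated in \cite{KM}) describes $P(T):=\det(1-TF|\H^{n-1}X)$ as the least common multiple of all complex polynomials $\prod_i(1-\alpha_iT)$ with the following property: for every $r$ and every smooth member $Y$ over $k_r$, the polynomial $\prod_i(1-\alpha_i^rT)$ divides $\det(1-TF|\H^{n-1}Y)$. If the lemma failed for $\alpha$, then $(1-\alpha T)P(T)$ would have this property.
\end{proof}

Such pencils exist after a finite extension of $k$, by \cite[Expos\'e XVII]{SGA7}.

\begin{theorem}\label{mainthm}
Assume $\Par(d)$ for $2\le d\le n$. Then every smooth projective variety of dimension at most $n$ over a finite field is standard.

In particular, if every complex Chow motive with trivial Betti cohomology is zero, then every smooth projective variety over a finite field or over $\bar{\bF}_p$ has a finite-dimensional Chow motive, and satisfies the standard conjecture of Lefschetz type.
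\end{theorem}
\begin{proof}
The second statement follows from the first and Lemma \ref{hyplemma}. We prove the first by induction on $n$, for all finite fields at once. In dimension zero it is clear. For curves it follows from \cite[Theorem 4.2]{Kim} and Lemma \ref{paritylemma}(1).

Let $X$ have dimension $n\ge 2$. By Lemma \ref{descentlemma}, we are free to replace $k$ with a finite extension. We may thus assume that $X$ is geometrically connected, and that it has a pencil as in Lemma \ref{gcdlemma} with a smooth member over $k$. Let $Z$ be the base locus. Any smooth member $Y$ can be placed over $0\in\bP^1$, so Theorem \ref{limitthm} gives a motive $E$ over the field of definition of $Y$. By induction, $Y$ and $Z$ are standard. We also have
\begin{equation}\label{blowupeq}
 h(\tilde X)\cong h(X)\oplus (h(Z)\ten\bL).
\end{equation}

\smallskip
\emph{Step 1: the eigenvalues of $E$.} The triangles \eqref{tri1} and \eqref{tri2} show that the virtual Frobenius module $\sum_w(-1)^w[\H^wE]$ is equal to
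\[
 \sum_w(-1)^w\Big([\H^wX]-[\H^wY]+[\H^{w-2}(Z)(-1)]-[\H^{w-2}(Y)(-1)]\Big),
\]
where the $w$th term is pure of weight $w$. By the weak Lefschetz theorem, this term vanishes for $w\le n-2$, and is $\pm[V(Y)]$ for $w=n-1$.

Since $E$ has parity $n$ and $F$ is invertible, Lemma \ref{paritylemma}(1) shows that $E$ is of Weil type. It also shows that
\begin{equation}\label{vanisheq}
 E_{\pi}=0
\end{equation}
whenever the roots of $\pi$ have weight less than $n$ and are not eigenvalues of Frobenius on $V(Y)$.

\smallskip
\emph{Step 2: weight $n$.} Take $Y$ defined over $k$. Since $E$ and $h(Y)$ are of Weil type, the two triangles and \eqref{blowupeq} show that $h(X)$ is of Weil type. The motives
\[
 h^{n-2}(Y)\ten\bL,\qquad E_{(n)},\qquad h^n(Y)
\]
all have parity $n$. Applying Lemma \ref{paritylemma}(3) to the weight $n$ parts of \eqref{tri1} and then \eqref{tri2}, we see that $h(\tilde X)_{(n)}$ has parity $n$. So does its summand $h^n(X)$.

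\smallskip
\emph{Step 3: weights below $n$.} Fix a polynomial, with Weil numbers as roots, which annihilates $F$ on $h(X)$. After enlarging $k$, we may assume that no ratio of two distinct roots is a root of unity. Let $\alpha$ be a root of weight $w<n$, with minimal polynomial $\pi$.

By Lemma \ref{gcdlemma}, there is a smooth member $Y$ over some $k_r$ for which $\alpha^r$ is not an eigenvalue on $V(Y)$. Then no root of the minimal polynomial $\rho$ of $\alpha^r$ is such an eigenvalue. We now work over $k_r$, where our assumption on the roots ensures that
\[
 M:=(h(X)_{\pi})_{k_r}=h(X_{k_r})_{\rho}.
\]
By \eqref{vanisheq}, we have $E_{\rho}=0$. The $\rho$-primary parts of \eqref{tri1} and \eqref{tri2} therefore combine to give an exact triangle
\[
 (h(Y)\ten\bL)_{\rho}\to h(\tilde X)_{\rho}\to h(Y)_{\rho}.
\]
The outer terms are Chow motives, so the connecting morphism is zero and the triangle splits. With \eqref{blowupeq}, this gives an isomorphism
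\begin{equation}\label{spliteq}
 M\oplus (h^{w-2}(Z)\ten\bL)_{\rho}\cong(h^{w-2}(Y)\ten\bL)_{\rho}\oplus h^w(Y)_{\rho}.
\end{equation}
The right-hand side has parity $w$, and hence so do $M$ and $h(X)_{\pi}$.

Since $Y$ and $Z$ are standard, each of the three terms of \eqref{spliteq} other than $M$ is isomorphic to its image under $(-)^*$. The category of numerical motives is semisimple, with objects of finite length (\cite{Jan}), so we may cancel these terms and deduce that $M$ and $M^*$ are isomorphic as numerical motives. Lift an isomorphism and its inverse to morphisms of Chow motives. By Lemma \ref{paritylemma}(4), both composites are unipotent, so
\[
 M\cong M^*
\]
as Chow motives over $k_r$.

\smallskip
\emph{Step 4: conclusion.} Summing over $\pi$, we find that $h^w(X)$ has parity $w$ for all $w<n$. By Step 2 and \eqref{dualeq}, the same is true for all $w$.

Only finitely many polynomials $\pi$ occur, so after a further extension of $k$ we have $h^w(X)\cong h^w(X)^*$ for all $w<n$. By \eqref{dualeq}, this gives isomorphisms
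\[
 \theta\co h^{2n-w}(X)\to h^w(X)\ten\bL^{n-w}.
\]
For any ample class $L$, the endomorphism $\theta\circ L^{n-w}$ of $h^w(X)\ten\bL^{n-w}$ is invertible on cohomology, by the hard Lefschetz theorem (\cite[Th\'eor\`eme 4.1.1]{Del1}). It is then invertible by Lemma \ref{paritylemma}(2), and so is $L^{n-w}$.
\end{proof}

\begin{remark}
For a given $X$, the proof uses the hypothesis only for finitely many complex motives, each of which comes from a cyclic cover as in Proposition \ref{affineprop}. No compactification of any lift is required to have good reduction.
\end{remark}

\subsection{Fibre functors}

We now return to the question of faithfulness. Write $\Num(k)$ for the category of numerical motives over $k$. The passage from finite-dimensionality to conservativity in the following proof is a familiar application of weight complexes.

\begin{corollary}\label{fibrecor}
Assume \eqref{faithful}. Then for every finite field $k$, there exist a field $\Lambda$ of characteristic zero and a conservative exact tensor functor
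\[
 \omega\co\DM(k)\to\cD^b(\Lambda),
\]
whose restriction to smooth projective varieties is a Weil cohomology theory satisfying the hard Lefschetz theorem.
\end{corollary}
\begin{proof}
The weight complex functor from $\DM(k)$ to the bounded homotopy category $K^b(\CHM(k))$ is exact and conservative (\cite{Bon}), and it is symmetric monoidal (\cite{Aok}).

The functor $K^b(\CHM(k))\to K^b(\Num(k))$ is also conservative. Indeed, suppose that a bounded complex $P$ of Chow motives has a contracting homotopy modulo numerical equivalence, and lift this to a graded map $\gamma$. The chain map $d\gamma+\gamma d$ is numerically equivalent to the identity. It preserves the weight decomposition of each term, so it is unipotent by Theorem \ref{mainthm} and Lemma \ref{paritylemma}(4). As it is also null-homotopic, $P$ is contractible.

By \cite{Jan}, the category $\Num(k)$ is semisimple. After the usual change of signs, it is Tannakian by \cite[Th\'eor\`eme 7.1]{Del2}, so it has a faithful exact tensor functor to graded vector spaces over some field $\Lambda$, with $h^w(X)$ placed in degree $w$. Applying this termwise and taking total complexes gives a conservative tensor functor $K^b(\Num(k))\to\cD^b(\Lambda)$. We let $\omega$ be the composite. The hard Lefschetz theorem holds because it holds for the Chow motives themselves.
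\end{proof}

\begin{remark}
The functor $\omega$ is a formal Weil cohomology theory of the kind considered in \cite[Remark 2.18]{Pri}, so it has an associated motivic dg coalgebra $C$ over $\Lambda$. Since $\omega$ factors through the derived category of $C$-comodules, Corollary \ref{fibrecor} shows that no non-zero geometric motive over $k$ is lost on passing to that category. We make no claim about non-compact objects of $\ker\omega$.
\end{remark}

\subsection{Example: motivic cohomology}

Once Frobenius is known to be annihilated by the expected polynomials, the arguments of \cite{Sou,Kah} apply to all varieties.

\begin{corollary}\label{BTcor}
Assume \eqref{faithful}.
\begin{enumerate}
 \item For $X$ smooth and projective over a finite field, we have
 \[
  \Hom(\one,h^w(X)(r)[i])=0\qquad\text{for all $i$, unless } w=2r.
 \]
 In particular, $\CH^r(X)=\CH^r(h^{2r}(X))$.
 \item If $K$ is a field of transcendence degree $d$ over $\bF_p$, then $\H^i(K,\Q(r))=0$ for all $i$ and all $r>d$. In particular, the Milnor $K$-groups $K^M_r(K)$ are torsion for $r>d$, as conjectured by Bass and Tate in \cite{BT}.
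\end{enumerate}
\end{corollary}
\begin{proof}
Morphisms commute with $F$, which acts on $\one(-r)$ as the Weil number $q^r$ of weight $2r$. This proves (1).

For (2), it suffices by continuity to treat a smooth $\bF_p$-variety $U$ of dimension $e\le d$. We show by induction on $e$ that $h(U)$ is of Weil type, with weights at most $2e$. If $U'\subset U$ is open and dense, then the Gysin triangles build the cone of $h(U)\to h(U')$ from shifts of motives $h(U'')\ten\bL^c$, with $U''$ smooth of dimension $e-c$ and $c\ge 1$. The assertions for $U$ and for $U'$ are therefore equivalent. By \cite{dJ}, some such $U'$ has a finite flat cover which is a dense open subset of a smooth projective variety, and $h(U')$ is a direct summand of the motive of this cover. The assertion thus follows from Theorem \ref{mainthm}.

Consequently $\Hom(\one(-r),h(U)[i])=0$ for $r>d$. The final statement follows from the isomorphism $K^M_r(K)\ten\Q\cong\H^r(K,\Q(r))$ of \cite{Tot}.
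\end{proof}

\end{document}
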